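\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The Lane-Emden heat flow beyond blow-up]
{Optimal partial regularity for the supercritical Lane-Emden heat flow beyond blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ge 3$ and $p>2^*=2n/(n-2)$ a positive solution of $u_t-\Delta u=|u|^{p-2}u$
may blow up and yet continue to exist as a minimal weak solution. Without any symmetry
assumption we show that, before the time of complete blow-up, the interior singular set
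of this continuation has parabolic Hausdorff dimension at most $\lfloor n-\mu\rfloor$,
where $\mu=2p/(p-2)$. This gains two dimensions over the known bounds. The estimate holds
for all increasing limits of classical solutions that belong to $L^p_{loc}$, and in this class
it is optimal whenever $\mu$ is not an integer. In particular, for every $p>2^*$ the set of singular
times has dimension $0$ if $n=3$ and at most $1/2$ if $n=4$.
\end{abstract}

\maketitle

\section{Introduction}
Let $n\ge3$ and $p>2^*=2n/(n-2)$. On a bounded domain $\Omega\subset\R^n$ with smooth
boundary we study the problem
\begin{equation}\label{1.1}
 u_t-\Delta u=|u|^{p-2}u\hbox{ in }\Omega,\quad u=0\hbox{ on }\partial\Omega,\quad
 u\big|_{t=0}=u_0\ge0 .
\end{equation}
Suppose that the classical solution blows up at a time $T<\infty$. By work of Baras-Cohen
\cite{BC} it has a canonical extension, the \emph{minimal solution}, which is finite almost
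everywhere up to a time $T_c\ge T$ of \emph{complete blow-up}. For subcritical exponents one has
$T_c=T$. For $p>2^*$, however, Galaktionov-V\'azquez \cite{GV} found that blow-up can
be incomplete. In fact, on any convex domain the borderline solutions of Ni-Sacks-Tavantzis
\cite{NST} satisfy $T<T_c=\infty$; see Chou-Du-Zheng \cite{CDZ}. How regular is the flow
between $T$ and $T_c$?

Continuation after blow-up is the problem behind the paper \cite{BS3} of Blatt-Struwe, which builds
on \cite{BS1}, \cite{BS2}. With $\mu=2p/(p-2)$, they identify the Morrey space $L^{2,\mu-2}$ as the
natural space for the profile $u(T)$. They show that small data in this space generate smooth solutions,
while certain large data blow up completely at once. Since $u(T)$ is not known to be small,
this leaves the question open.

For radial solutions the answer is known. Using intersection numbers, Fila-Matano-Pol\'a\v cik \cite{FMP}
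and Matano-Merle \cite{MM} proved that the continuation becomes smooth again immediately.
Without symmetry, Chou-Du-Zheng \cite{CDZ} showed that the singular set in space-time has parabolic
dimension at most $n+2-\mu$. Wang-Wei \cite{WW} developed dimension reduction for ``suitable weak
solutions'', and for $\mu\notin\N$ Wang-Wei-Wu \cite{WWW} bounded by $d=\lfloor n-\mu\rfloor$
the dimension of the set of singular points not of ODE type in a \emph{single time slice}.
In space-time no bound below $d+2$ can hold for suitable weak solutions when $\mu\notin\N$, because the singular
steady state on $\R^{n-d}$, extended constantly to $\R^n$, is such a solution.
As the time axis has parabolic dimension $2$, these results do not rule out, for any $n$ and $p$, that
the continuation is singular at every time between $T$ and $T_c$.

Here we show that the entire singular set of the minimal solution in $\Omega\times]0,T_c[$ has parabolic dimension at most
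$d$. When $d\le1$, and so for all $p>2^*$ if $n=3$ or $4$, it follows that the flow is regular at almost
every time. On convex domains we then obtain a structure theorem like that of Leray for the Navier-Stokes system.

The two additional dimensions in the earlier bounds are due to singularities that resemble steady states.
In the relevant range these are infinitely unstable. To exploit this we write $u$ as an increasing limit of
classical solutions $u_k$ and follow the gap $u-u_k$ from small to large scales in the \emph{future} of a
singular point. At each scale the gap loses at most a fixed factor, and at a scale where $u$ is almost
steady it gains an arbitrarily large one. Since $u_k\to u$, almost steady scales must be rare, and this suffices for a
covering argument. If $\mu$ is an integer, as for the quadratic and the cubic equation, energy
may also concentrate in bubbles that the gap does not detect. We then show that a loss of
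concentrated energy is passed on from each scale to the next.

Several of our tools are known. We use the monotonicity formula of Giga-Kohn \cite{GK}, the
$\eps$-regularity theory of \cite{CDZ}, \cite{WW}, cone splitting as in White \cite{Wh}, and the
counting of scales of Cheeger-Haslhofer-Naber \cite{CHN}. Our treatment of defect measures starts from
ideas of Lin \cite{Lin} and from \cite{WW}. The separation of ordered solutions across scales
is also used in the work of Chodosh-Mantoulidis-Schulze \cite{CMS} on generic regularity of
minimizing hypersurfaces.

The results are stated in Section 2. Section 3 collects the facts on blow-up limits that we need, and
Section 4 contains the instability argument. The proofs are completed in Sections 5 and 6, which
end with examples and open problems.

\section{Partial regularity beyond blow-up}
We fix $p>2^*$ and set
\begin{equation*}
 \alpha=\frac2{p-2},\qquad \mu=p\alpha=2\alpha+2\in\,]2,n[,\qquad d=\lfloor n-\mu\rfloor .
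\end{equation*}
Points of space-time are written $z=(x,t)$. Distances and diameters refer to the parabolic metric
$\max\{|x-x'|,|t-t'|^{1/2}\}$, with Hausdorff measures $\cP^s$ and dimension $\dim_{\cP}$. We let
\begin{equation*}
 Q_r(z)=B_r(x)\times]t-r^2,t+r^2[,\qquad P_r(z)=B_r(x)\times]t-r^2,t[,
\end{equation*}
and omit the center if it is $0$.

Let $u_1\le u_2\le\dots$ be classical solutions, of any sign, of
\begin{equation}\label{2.1}
 u_t-\Delta u=|u|^{p-2}u
\end{equation}
on an open set $D\subset\R^n\times\R$, and let $u=\lim_k u_k$. The \emph{singular set} $\Sigma$ consists of the
points of $D$ having no neighborhood on which $u$ is bounded. It is relatively closed, and $u$ is a classical
solution on $D\setminus\Sigma$. Our main result is local.

\begin{theorem}\label{thm1}
If the increasing limit $u$ belongs to $L^p_{loc}(D)$, then $\dim_{\cP}\Sigma\le d$.
\end{theorem}

For $\mu\notin\N$ the bound is attained; see Section \ref{opt}. Next recall the Joseph-Lundgren exponent,
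$p_{JL}=2+4/(n-4-2\sqrt{n-1})$ for $n\ge11$ and $p_{JL}=\infty$ for $n\le10$. Below this exponent
no singularity can persist, whatever the value of $d$.

\begin{theorem}\label{thm2}
Let $u$ be as in Theorem \ref{thm1} and suppose that $p<p_{JL}$. Then for any curve
$\xi\in C^{1/2}(\R;\R^n)$ the set $\{t;\,(\xi(t),t)\in\Sigma\}$ has Lebesgue measure zero.
\end{theorem}

This fails for every $p\ge p_{JL}$. For problem \eqref{1.1} we obtain the following result. The definitions of
the minimal solution and of $T_c$ are recalled in Section 6.

\begin{theorem}\label{thm3}
Let $0\le u_0\in L^\infty(\Omega)$, and let $u$ be the minimal solution of \eqref{1.1}.

i) Theorems \ref{thm1} and \ref{thm2} apply to $u$ on $D=\Omega\times]0,T_c[$. In particular,
$\dim_\cP\Sigma\le d$, and the set $\mathcal T=\{t;\,(x,t)\in\Sigma\hbox{ for some }x\}$ of singular times
has Hausdorff dimension at most $d/2$.

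ii) If $\Omega$ is convex, then $\mathcal T$ is closed in $]0,T_c[$, and $u$ is a classical solution on
$\bar\Omega\times(]0,T_c[\setminus\mathcal T)$.
\end{theorem}

Thus $\mathcal T$ has dimension $0$ if $(n-3)p<2(n-1)$, and dimension at most $1/2$ if $(n-4)p<2(n-2)$.
No assumption on the blow-up rate is made.

\section{Monotonicity and blow-up limits}
In Sections 3--5 we let $u_k$, $u$, $\Sigma$ be as in Theorem \ref{thm1}. Equation \eqref{2.1} is invariant under the scaling
\begin{equation*}
 v^{z_0,r}(x,t)=r^\alpha v(x_0+rx,t_0+r^2t).
\end{equation*}
We may therefore assume that $\bar Q_4\subset D$ and consider only $\Sigma_0=\Sigma\cap Q_{1/8}$.
Constants may depend on $n$, $p$ and the sequence $(u_k)$, but not on $k$.

\subsection{Morrey bounds and $\eps$-regularity}
The results of this subsection are known (see \cite{CDZ}, \cite{WW}); we include short proofs of the versions we use.
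Let
\begin{equation*}
 e(v)=\tfrac12|\nabla v|^2-\tfrac1p|v|^p,\qquad S(v)=e(v)\,\mathrm{Id}-\nabla v\otimes\nabla v .
\end{equation*}
A classical solution $v$ of \eqref{2.1} satisfies
\begin{gather}
 \tfrac12(\partial_t-\Delta)v^2=|v|^p-|\nabla v|^2,\label{3.1}\\
 \partial_te(v)=\dv(v_t\nabla v)-v_t^2,\qquad \dv S(v)=-v_t\nabla v.\label{3.2}
\end{gather}
Testing the first two identities with squares of cut-off functions, for $K\Subset K'$ we obtain
\begin{equation}\label{3.3}
 \int_K(|\nabla v|^2+v_t^2)\,dz\le C(K,K')\int_{K'}(|v|^p+v^2)\,dz .
\end{equation}
Since $u_k\to u$ in $L^p(Q_4)$, the $u_k$ are bounded in $H^1(Q_3)$, and hence
$\int_{B_3}u_k^2(t)\,dx\le C$ for $|t|<9$. The local energy estimate for $u_k-u_l$ shows that
$\nabla u_k\to\nabla u$ in $L^2(Q_3)$.

Fix $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$. For $v=u_k$, $z_0\in Q_1$ and $0<\tau\le2$ let
$G=(4\pi\tau)^{-n/2}e^{-|x-x_0|^2/4\tau}$ and, with all integrals taken at time $t_0-\tau$, set
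\begin{equation*}
 I=\tau^\alpha\!\int v^2\chi G\,dx,\quad J=\tau^{\mu/2}\!\int|v|^p\chi G\,dx,\quad
 H=\tau^{\mu/2}\!\int e(v)\chi G\,dx+\frac\alpha4I .
\end{equation*}
Also let $Y_{z_0}=(x-x_0)\cdot\nabla+2(t-t_0)\partial_t$ and $\Lambda_{z_0}v=\alpha v+Y_{z_0}v$.
The identities of Giga-Kohn \cite{GK} give
\begin{gather}
 H(\tau_2)-H(\tau_1)\ge\frac14\int_{\tau_1}^{\tau_2}\tau^{\alpha-1}\int(\Lambda_{z_0}v)^2\chi G\,dx\,d\tau-C\tau_2
 \quad(\tau_1<\tau_2),\label{3.4}\\
 -\frac\tau2I'(\tau)\ge\frac2\mu J(\tau)-2H(\tau)-C\tau .\label{3.5}
\end{gather}
Here the terms with derivatives of $\chi$ are controlled by the bounds above, since $G$ and $\nabla G$ are
$O(\tau^N)$ for every $N$ on the support of $\nabla\chi$. With a fixed $0\le\vartheta\in C_c^\infty(]1,2[)$ of integral $1$ we define
\begin{equation*}
 \Theta(v;z_0,r)=\int H(sr^2)\vartheta(s)\,ds,\qquad0<r\le1 .
\end{equation*}
This is an integral over space-time, and so it also makes sense for $v=u$. The function $\Theta(u;\cdot,\cdot)$ is continuous and is the
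locally uniform limit of $\Theta(u_k;\cdot,\cdot)$.

\begin{lemma}\label{lem3.1}
There are $C,\eps_0>0$ such that for $v=u_k$, $k\in\N$, the following holds.

i) For $z\in Q_{1/2}$ and $r\le1/4$ we have
\begin{equation*}
 \int_{Q_r(z)}\big(|v|^p+|\nabla v|^2+r^{-2}v^2+r^2v_t^2\big)\le Cr^{n+2-\mu}.
\end{equation*}

ii) If $z\in Q_{1/4}$, $r\le\eps_0$ and $\int_{P_r(z)}|v|^p\le\eps_0r^{n+2-\mu}$, then $|v|\le Cr^{-\alpha}$ on $Q_{r/C}(z)$.
\end{lemma}

\begin{proof}
Suppose that $\Theta(v;z_0,r)\le h$ and $r^2\le h$. By \eqref{3.4} we have $H\le Ch$ on $]0,r^2]$.
Since $J\ge I^{p/2}$, inequality \eqref{3.5} forces $I^{p/2}\le Ch$ on $]0,r^2]$; otherwise $I$ would become
infinite at some $\tau>0$. Integrating \eqref{3.5} over $[s^2,3s^2]$ against $d\tau/\tau$, we find
\begin{equation}\label{3.6}
 s^{\mu-n-2}\int_{Q_s(x_0,t_0-2s^2)}|v|^p\le C(h+h^{2/p})\quad\hbox{for }s\le r/2 .
\end{equation}
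The choice $r=1$, $h=C$, together with \eqref{3.3}, H\"older's inequality and scaling, gives i).

Let $z_0\in Q_{1/3}$, $r\le1/4$ and $L\ge1$. By i) and the decay of $G$ we have $|\Theta(v;z_0,r)|\le C$, and
\begin{equation}\label{3.7}
 \hbox{the region $|x-x_0|>Lr$ contributes $O(L^{-1}+r)$ to $\Theta(v;z_0,r)$.}
\end{equation}
In the situation of ii) let $\rho=r/4L$. From \eqref{3.3} and \eqref{3.7}, for $z_0\in Q_{\rho/2}(z)$ we obtain
$\Theta(v;z_0,\rho)\le C(L)\eps_0^{2/p}+C(L^{-1}+\eps_0)$. Given $0<h<1$, we choose $L$ large and then
$\eps_0$ small. Then \eqref{3.6} yields $s^{\mu-n-2}\int_{Q_s(z')}|v|^p\le Ch^{2/p}$ for all
$Q_s(z')\subset Q:=Q_{\rho/4}(z)$.

Let $z'$ maximize $\mathrm{dist}(z',\partial Q)^\alpha|v(z')|$ on $\bar Q$. If the maximum exceeds $2^\alpha$, then with
$s=|v(z')|^{-1/\alpha}$ we have $|v^{z',s}|\le2^\alpha$ on $Q_1$ and $|v^{z',s}(0)|=1$. Interior
estimates give $\int_{Q_1}|v^{z',s}|^p\ge c(n,p)>0$, which is impossible for small $h$. This proves ii).
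\end{proof}

We note two consequences. For $z\in\Sigma_0$ and $r\le\eps_0$ there holds
\begin{equation}\label{3.8}
 \int_{P_r(z)}|u_k|^p>\eps_0r^{n+2-\mu}\quad\hbox{for all large }k .
\end{equation}
Moreover, $\Theta(u;z,\cdot)$ is bounded, and $\Theta(u;z,\rho)\le\Theta(u;z,r)+Cr^2$ for $\rho\le r$. Hence
\begin{equation}\label{3.9}
 \osc_{0<r\le R}\Theta(u;z,r)\to0\quad\hbox{as }R\to0 .
\end{equation}

\subsection{Blow-up sequences}
A \emph{blow-up sequence} is a sequence $v_j=u_{k_j}^{z_j,r_j}$ with $z_j\in\Sigma_0$, $r_j\to0$ and arbitrary
$k_j$. By Lemma \ref{lem3.1} it is bounded in $H^1_{loc}\cap L^p_{loc}(\R^{n+1})$. We always pass to a subsequence such that
$v_j\to U$ weakly in this space and strongly in $L^q_{loc}$ for $q<p$, and such that
$|v_j|^pdz\to\nu$ and $e(v_j)dz\to\cE$ as Radon measures. Since $u_k\ge u_1$, we have $v_j\ge-Cr_j^\alpha$. Thus $U$ is
a nonnegative weak solution of \eqref{2.1}. By \eqref{3.1},
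\begin{equation}\label{3.10}
 \nu=\mu\,\cE+\frac\mu4(\partial_t-\Delta)U^2 .
\end{equation}
For $0\le\eta\in C_c^\infty(\R^n)$ the functions $t\mapsto\int e(v_j)\eta\,dx$ are bounded in $W^{1,1}_{loc}$ by \eqref{3.2}, and so they are
locally uniformly bounded. Hence for $a<b$ in a bounded range we have
\begin{equation}\label{3.11}
 \int_{\R^n\times]a,b[}\eta\,d\nu\le C(b-a)+C\int_a^b\int_{\supp\eta}(|UU_t|+U^2)\,dx\,dt .
\end{equation}
In particular, $\nu$ gives no mass to any time slice.

If $\hat z_j$ are points whose rescaled coordinates converge to $z_0$, then by \eqref{3.7} we have
$\Theta(u_{k_j};\hat z_j,\rho r_j)\to\Theta_\infty(z_0,\rho)$ for all $\rho>0$. Here $\Theta_\infty$ is defined like $\Theta$, with
$U$, $\cE$, $1$ in place of $v$, $e(v)dz$, $\chi$.

\begin{lemma}\label{lem3.2}
For $z_0\in\R^{n+1}$ the following are equivalent:
\begin{itemize}
\item[a)] $\Theta_\infty(z_0,\cdot)$ is constant;
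\item[b)] $\Lambda_{z_0}v_j\to0$ in $L^2_{loc}(\{t<t_0\})$;
\item[c)] $(\alpha+Y_{z_0})U=0$ and $(\mu+Y_{z_0})\cE=0$ on $\{t<t_0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{3.4}, a) implies b). The identity
\begin{equation*}
 (\mu+Y_{z_0})e(v)=\dv(\Lambda_{z_0}v\,\nabla v)-v_t\,\Lambda_{z_0}v
\end{equation*}
shows that b) implies c). Finally, c) says that $U$ and $\cE$ are invariant on $\{t<t_0\}$ under the scaling centered at $z_0$, which gives a).
\end{proof}

We call such a point $z_0$ a \emph{center} of the sequence.

\begin{lemma}\label{lem3.3}
Let $z^1=(x^1,t^1)$ be a center, and let $V$ be the space of all $y\in\R^n$ such that $y\cdot\nabla$ annihilates $U$ and $\cE$ on $\{t<t^1\}$.

i) If $\nu(\{t\le t^1\})>0$, then $\dim V\le d$.

ii) Every center $z^2$ with $t^2\le t^1$ satisfies $x^2-x^1\in V$. If $t^2<t^1$, then $\partial_tv_j$, $\nabla_Vv_j$ and
$\alpha v_j+(x-x^2)\cdot\nabla v_j$ tend to $0$ in $L^2_{loc}(\{t<t^1\})$.
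\end{lemma}

\begin{proof}
i) Let $z^1=0$. By \eqref{3.10} the measure $\nu$ shares the symmetries of $(U,\cE)$, and by \eqref{3.11} and scaling $\nu(P_1)>0$.
Suppose that $q=\dim V>n-\mu$. For small $r$ the set $P_1$ contains $cr^{-q}$ disjoint cylinders $P_r(y,0)$ with $y\in V$, and
\begin{equation*}
 \int_{P_r(y,0)}U_t^2=r^{n-\mu}\int_{P_1}U_t^2,\qquad\nu(P_r(y,0))=r^{n+2-\mu}\nu(P_1).
\end{equation*}
Since $U_t\in L^2(P_1)$, the first relation forces $U_t=0$ for $t<0$. Then \eqref{3.11} gives
$\nu(B_1\times]-r^2,0[)\le Cr^2$. For small $r$ this contradicts the second relation.

ii) On $\{t<t^2\}$ both $U$ and $\cE$ are annihilated by
\begin{equation*}
 Z=Y_{z^2}-Y_{z^1}=(x^1-x^2)\cdot\nabla+2(t^1-t^2)\partial_t ,
\end{equation*}
and so also by $[Z,Y_{z^1}]=(x^1-x^2)\cdot\nabla+4(t^1-t^2)\partial_t$. Hence they are annihilated by $(x^1-x^2)\cdot\nabla$ and by
$(t^1-t^2)\partial_t$. Scaling about $z^1$ extends this to $\{t<t^1\}$. If $t^2<t^1$, it follows from c) that all points of
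$(x^1+V)\times]-\infty,t^1]$ are centers. The claim is obtained by subtracting the relations b) for these points from one another.
\end{proof}

\section{Instability of steady singularities}
In this section we fix a number $0<\gamma\le1/8$ and an integer $\ell\ge0$ such that $m=n-\ell$ satisfies
\begin{equation}\label{4.1}
 0<m-\mu<2+2\sqrt{m-1}.
\end{equation}
The choice $\ell=\max\{d-1,0\}$ is always admissible, since then $0<m-\mu<2$. The choice $\ell=0$ is admissible precisely when $p<p_{JL}$.

For $z\in\Sigma_0$ and $0<r\le1$, writing $v=u_k^{z,r}$, we define
\begin{align*}
 \kappa(z,r)&=\liminf_{k\to\infty}\int_{Q_1}v_t^2,\\
 \omega(z,r)&=\liminf_{k\to\infty}\ \min_{\dim V=\ell}\int_{Q_1}\big(v_t^2+|\alpha v+x\cdot\nabla v|^2+|\nabla_Vv|^2\big),
\end{align*}
where $V$ ranges over subspaces of $\R^n$. Clearly $\kappa\le\omega$. Our aim is to show that $\omega$ is rarely small.

\subsection{Growth of the gap}
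We need the known instability of homogeneous steady states; compare Wang \cite{Wa}.

\begin{lemma}\label{lem4.1}
Let $0\le U\in H^1_{loc}\cap L^p_{loc}(\R^n)$ be a weak solution of $-\Delta U=U^{p-1}$ that is homogeneous of degree $-\alpha$ and
invariant under translations in an $\ell$-dimensional subspace. If $(p-1)\int U^{p-2}\varphi^2\le\int|\nabla\varphi|^2$ for all
$\varphi\in C_c^\infty(\R^n)$, then $U=0$.
\end{lemma}

\begin{proof}
Using test functions that vary slowly in the invariant directions, we obtain the same inequality on $\R^m$. There
$U=|x|^{-\alpha}\psi$ with $\psi\in H^1\cap L^p(S^{m-1})$, and the equation gives
\begin{equation*}
 \int_{S^{m-1}}\psi^p=\int_{S^{m-1}}\big(|\nabla\psi|^2+\alpha(m-2-\alpha)\psi^2\big).
\end{equation*}
By approximation we may take $\varphi=\psi\,|x|^{1-m/2}\zeta(L^{-1}\log|x|)$ with $\zeta\in C_c^\infty(\R)$. As $L\to\infty$ this yields
$(p-1)\int\psi^p\le\int(|\nabla\psi|^2+\frac14(m-2)^2\psi^2)$. But by \eqref{4.1} we have
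\begin{equation*}
 (p-1)\alpha(m-2-\alpha)-\tfrac14(m-2)^2=m-1-\tfrac14(m-\mu-2)^2>0 .
\end{equation*}
Hence $\psi=0$.
\end{proof}

Let $F=B_{1/4}\times]1/8,1/4[$. We measure the gap between $u$ and $u_k$ in the future of $z$ by
\begin{equation*}
 a_k(z,r)=\int_F(u-u_k)^{z,r},\qquad b_k(z,r)=\int_F\big((u-u_k)^{z,r}\big)^p .
\end{equation*}
For $l>k$ the function $w=(u_l-u_k)^{z,r}\ge0$ satisfies $w_t\ge\Delta w$. Comparison with the Dirichlet heat kernel of $B_1$ shows that
\begin{equation}\label{4.2}
 \int_Kw\le C(K,K')\min_{K'}w
\end{equation}
whenever $K,K'\subset Q_1$ are compact and $K$ lies strictly earlier than $K'$. We apply this with $K'=\bar F$ and $K=\bar F_\gamma$, where
$F_\gamma=B_{\gamma/4}\times]\gamma^2/8,\gamma^2/4[$. With a constant $C_1=C_1(n,p,\gamma)\ge1$ we find
\begin{equation}\label{4.3}
 \int_Fw^{0,\gamma}\le C_1\min_{\bar F}w,\qquad a_k(z,\gamma r)\le C_1a_k(z,r).
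\end{equation}
When $\omega$ is small the last estimate can be improved. Set $\delta_0=\frac128^{\mu-n-1}\eps_0$.

\begin{lemma}\label{lem4.2}
For every $L\ge1$ there is $\eps>0$ with the following property. If $z\in\Sigma_0$, $k\in\N$, if the numbers $r$, $\omega(z,r)$, $a_k(z,r)$ are at most $\eps$, and if
$b_k(z,r)\le\delta_0$, then
\begin{equation*}
 a_k(z,\gamma r)\le L^{-1}a_k(z,r).
\end{equation*}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $z_j,k_j,r_j$ for $\eps=1/j$. By \eqref{4.3} the numbers $a_j=a_{k_j}(z_j,r_j)$ are positive. Let
\begin{equation}\label{4.4}
 v_j=u_{l_j}^{z_j,r_j},\qquad v_j'=u_{k_j}^{z_j,r_j},\qquad w_j=v_j-v_j'\ge0 .
\end{equation}
We choose $l_j>k_j$ large and such that the minimum in the definition of $\omega$ is at most $2/j$ for $v_j$, such that \eqref{3.8} holds for $u_{l_j}$ on $P_{r_j/8}(z_j)$,
and such that $\int_Fw_j^{0,\gamma}>a_j/L$. Let $U,\nu$ be the limits associated with $(v_j)$. On $Q_1$ the function $U$ is independent of time,
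homogeneous of degree $-\alpha$, and invariant in $\ell$ directions. We extend it from $B_1$ to $\R^n$ by homogeneity. Since $a_j\to0$, we may assume
that $v_j'\to U$ almost everywhere on $F$ and in $L^q(F)$ for $q<p$.

The functions $h_j=w_j/a_j$ satisfy $\int_Fh_j\le1$, and $h_j\ge(C_1L)^{-1}$ on $F$ by \eqref{4.3}. Hence $\log h_j$ is bounded in $L^q(F)$ for every $q<\infty$. Moreover,
$(\partial_t-\Delta)h_j\ge(p-1)(v_j')_+^{p-2}h_j$. Multiplying by $\phi^2/h_j$, where $\phi\in C^1_c(F)$, and using that
$\nabla h_j\cdot\nabla(\phi^2/h_j)\le|\nabla\phi|^2$, we obtain
\begin{equation}\label{4.5}
 (p-1)\int(v_j')_+^{p-2}\phi^2\le\int|\nabla\phi|^2-2\int\phi\phi_t\log h_j .
\end{equation}
First let $\phi=\varphi(x)\zeta(t)$ with a fixed $\zeta$. Fatou's lemma and H\"older's inequality give
\begin{equation*}
 (p-1)\int U^{p-2}\varphi^2dx\le\int|\nabla\varphi|^2dx+C\|\varphi^2\|_{L^{n/(n-1)}}\quad\hbox{for }\varphi\in C_c^\infty(B_{1/4}).
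\end{equation*}
Given any $\varphi\in C_c^\infty(\R^n)$, we insert $\varphi(\cdot/\rho)$ for small $\rho$. The first two terms scale like $\rho^{n-2}$ and the last like $\rho^{n-1}$. Letting
$\rho\to0$, from Lemma \ref{lem4.1} we conclude that $U=0$.

Next let $\phi=\eta v_j'$ with $\eta\in C_c^\infty(F)$. Then $\phi_t$ is bounded in $L^2$ and $\phi\to0$ in $L^q$ for $2<q<p$, so the last term in \eqref{4.5} tends to $0$.
By \eqref{3.1} we have $\int|\nabla\phi|^2=\int\eta^2|v_j'|^p+o(1)$. Since $v_j'\ge-o(1)$, it follows that $(p-2)\int\eta^2|v_j'|^p\to0$. Therefore
\begin{equation*}
 \nu(F)\le\liminf_{j\to\infty}\int_Fw_j^p\le\delta_0 .
\end{equation*}
On the other hand, $\partial_tv_j\to0$ in $L^2(Q_1)$, so \eqref{3.2} and \eqref{3.10} show that $\nu=\nu_0\otimes dt$ on $Q_1$. By \eqref{3.8} we have
$\nu_0(\bar B_{1/8})\ge8^{\mu-n}\eps_0$. Thus $\nu(F)\ge2\delta_0$, a contradiction.
\end{proof}

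\subsection{Concentration of energy}
To iterate Lemma \ref{lem4.2} we have to control $b_k$. We use the theorems of Marstrand and Preiss (see \cite{Pr}, \cite{DL}) in the following form.
Suppose that for a non-zero Radon measure $\sigma$ on a ball in $\R^n$ the density $\lim_{r\to0}r^{-s}\sigma(B_r(x))$ exists in $]0,\infty[$ for $\sigma$-almost every $x$.
Then $s$ is an integer, and for $\sigma$-almost every $x$ the measures $r^{-s}\sigma(x+r\,\cdot)$ converge as $r\to0$ to a multiple of $\mathcal H^s$ on an $s$-dimensional subspace.

Let $p'=p/(p-1)$. The next lemma gives a lower bound for the density of concentrated energy of approximate steady states.

\begin{lemma}\label{lem4.3}
Let $\mu\in\N$. Let $0\le W_j\in C^2(B_1)$ be bounded in $H^1\cap L^p$, with $W_j\to0$ in $L^2_{loc}$ and $e(W_j)dx\to\sigma/\mu$. Suppose that
\begin{equation*}
 -\Delta W_j=W_j^{p-1}+R_j+F_j,\qquad\dv\big(S(W_j)+E_j\big)=G_j ,
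\end{equation*}
where all terms are continuous, $R_j\to0$ in $L^{p'}_{loc}$, $E_j\to0$ in $L^1_{loc}$, and $F_j^2+|G_j|$ is bounded in $L^1$.
If $\lim_{r\to0}r^{-d}\sigma(B_r(x))$ exists in $]0,\infty[$ for $\sigma$-almost every $x$, then it is $\sigma$-almost everywhere at least $\theta_0=\theta_0(n,p)>0$.
\end{lemma}

\begin{proof}
Here $d=n-\mu\ge1$. Testing the first equation with $\eta W_j$ shows that both $W_j^pdx$ and $|\nabla W_j|^2dx$ converge to $\sigma$. We may assume that
$(F_j^2+|G_j|)dx$ converges to a measure $\sigma'$. At $\sigma$-almost every point $x$ we have $\sigma'(B_r(x))=O(r^d)$, and the rescalings of $\sigma$ converge to
$\theta\mathcal H^d$ on a $d$-plane, where $\theta>0$. It suffices to bound $\theta$ from below at such a point.

Under the scaling $W\mapsto r^\alpha W(x+r\,\cdot)$ the integrals of $F_j^2$ and $|G_j|$ acquire the factors $r^{2-d}$ and $r^{1-d}$. A diagonal sequence, again called $W_j$,
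therefore satisfies the hypotheses on $B_4$ with $F_j^2+|G_j|\to0$ in $L^1$ and with $\sigma=\theta\mathcal H^d$ on the plane $\{x'=0\}$. Here we use coordinates $(x',y)\in\R^\mu\times\R^d$.
Away from this plane $W_j\to0$ in $H^1_{loc}\cap L^p_{loc}$. After multiplying by a cut-off function of $x'$ we may thus assume that all functions
are defined for $|y|<3$ and vanish for $|x'|\ge1$.

Testing the second equation with the vector field $\eta(y)x'$ gives
\begin{equation*}
 \int\eta\big(\mu e(W_j)-|\nabla_{x'}W_j|^2\big)\to0 .
\end{equation*}
Hence $\nabla_yW_j\to0$ in $L^2_{loc}$. Let $e_j(y)=\int e(W_j)\,dx'$. Integrating the $y$-components of the second equation in $x'$, we find
$\nabla e_j=\dv A_j+g_j$, where $A_j,g_j\to0$ in $L^1_{loc}$. Moreover, $e_j\to\theta/\mu$ in distributions.

As in the strong constancy lemma of Allard \cite{Al}, it follows that $e_j\to\theta/\mu$ in measure on $\{|y|<1\}$. Indeed, let $\eta$ be a cut-off function with $\eta=1$ for $|y|<2$, and let
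$e_j'$ be the Newtonian potential with $\Delta e_j'=\dv\dv(\eta A_j)+\dv(\eta g_j)$. Then $e_j'\to0$ in distributions and, by the weak $L^1$ estimate for singular integrals, locally in measure.
The functions $e_j-e_j'$ are harmonic for $|y|<2$, and so they converge to $\theta/\mu$ locally uniformly there.

Since $\int_{|y|<2}|\Delta W_j|^{p'}\le C\theta+o(1)$, the Calder\'on-Zygmund inequality gives
\begin{equation*}
 \int_{|y|<1}\big(|\nabla W_j|^2+|\nabla^2W_j|^{p'}\big)\le C\theta+o(1),
\end{equation*}
with $C=C(n,p)$. By Chebyshev's inequality, for large $j$ there is a slice $W=W_j(\cdot,y)$ on which $e_j(y)\ge\theta/2\mu$, $\int|\nabla_yW_j|^2dx'\le\theta/2\mu$, and
$\int(|\nabla_{x'}W|^2+|\Delta_{x'}W|^{p'})dx'\le C\theta$. Now $p=2\mu/(\mu-2)$ is the Sobolev exponent of $\R^\mu$, so
\begin{equation*}
 \frac\theta{2\mu}\le\int_{\R^\mu}|\nabla_{x'}W|^2dx'\le\|W\|_{L^p}\|\Delta_{x'}W\|_{L^{p'}}\le C\theta^{1/2+1/p'} .
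\end{equation*}
Since $p'<2$, the claim follows.
\end{proof}

\begin{lemma}\label{lem4.4}
There are $0<\delta\le\delta_0$ and $\eps_1>0$ with the following property. Let $z\in\Sigma_0$, $k\in\N$, and suppose that the numbers $r$, $\kappa(z,r)$, $a_k(z,r)$ are at most $\eps_1$.

i) If $\mu\notin\N$, then $b_k(z,r)\le\delta$.

ii) If $\mu\in\N$ and $b_k(z,r)\le\delta$, then also $b_k(z,\gamma r)\le\delta$.
\end{lemma}

\begin{proof}
Let $\delta=\delta_0$ in case i) and $\delta=\min\{\delta_0,\frac128^{\mu-n-1}\theta_0\}$ in case ii). Suppose that no $\eps_1$ has the stated property. Then we obtain blow-up sequences as in \eqref{4.4} with
$\partial_tv_j\to0$ in $L^2(Q_1)$ and $\int_Fw_j\to0$, and with
\begin{equation}\label{4.6}
 \hbox{i)}\ \int_Fw_j^p>\delta,\qquad\hbox{or}\qquad\hbox{ii)}\ \int_Fw_j^p\le\delta<\gamma^{\mu-n-2}\int_{F_\gamma}w_j^p ,
\end{equation}
respectively. As before, $\nu=\nu_0\otimes dt$ on $Q_1$. We may assume that $w_j^pdz\to\sigma\le\nu$. By \eqref{4.2} and the bound in $L^p$ we have $w_j\to0$ in $L^2_{loc}(Q')$, where
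$Q'=B_1\times]-1,1/4[$. In Steps 1--3 all limits are taken locally in $Q'$, and we mostly drop the index $j$.

\emph{Step 1: $v'$ and $w$ decouple.} Choose $c_j\downarrow0$ with $v'+c_j>0$ on $Q_1$. Set
\begin{equation*}
 \bar v=v+c_j,\qquad f=w/\bar v\in[0,1[,\qquad g=1-f,\qquad\Psi=\tfrac12(1-g^2).
\end{equation*}
Note that $0\le\bar v\Psi\le w$. The positive functions $\bar v$ and $g\bar v=v'+c_j$ solve \eqref{2.1} up to errors that tend to $0$ in $L^{p'}$. Hence
\begin{equation*}
 \bar v^2f_t-\dv(\bar v^2\nabla f)=\bar v^pg(1-g^{p-2})+o(1)\quad\hbox{in }L^1 .
\end{equation*}
Testing with $g\eta$, where $0\le\eta\in C_c^\infty(Q')$, we obtain
\begin{align*}
 \int\eta\big(\bar v^2|\nabla f|^2+\bar v^pg^2(1-g^{p-2})\big)
 &=-\int\Psi\big(\partial_t(\bar v^2\eta)+\dv(\bar v^2\nabla\eta)\big)+o(1)\\
 &\le C\int_{\supp\eta}w\,(\bar v+|v_t|+|\nabla v|)+o(1)\to0 .
\end{align*}
Thus $\bar v\nabla f\to0$ in $L^2$. Since $\bar v$ is bounded in $L^p$, we also have $\bar v^p\Phi(f)\to0$ in $L^1$ for every $\Phi\in C([0,1])$ with $\Phi(0)=\Phi(1)=0$.
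Testing the equation for $\bar v$ with $\bar vfg\eta=wg\eta$ now shows that $fg|\nabla v|^2\to0$ in $L^1$. We have $\nabla w=f\nabla v+o(1)$ and $\nabla v'=g\nabla v+o(1)$ in $L^2$, and therefore
\begin{equation}\label{4.7}
\begin{gathered}
 e(v)-e(v')-e(w)\to0,\quad S(v)-S(v')-S(w)\to0\quad\hbox{in }L^1,\\
 w_t-\Delta w-w^{p-1}\to0\quad\hbox{in }L^{p'}.
\end{gathered}
\end{equation}

Next, $\bar vg_t=v_t'-gv_t$ is bounded in $L^2$ and $v_t\to0$ in $L^2$. Hence $v_t'\nabla v'=-\frac12\Psi_t\nabla\bar v^2+o(1)$ in $L^1$. In the identity
\begin{equation*}
 \Psi_t\nabla\bar v^2=\partial_t(\Psi\nabla\bar v^2)-\nabla(\Psi\,\partial_t\bar v^2)+\nabla\Psi\,\partial_t\bar v^2
\end{equation*}
the three products on the right are bounded by $2w|\nabla v|$, $2w|v_t|$ and $2|\bar v\nabla f||v_t|$. It follows that
\begin{equation}\label{4.8}
 v_t'\nabla v'\to0\quad\hbox{in distributions.}
\end{equation}

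\emph{Step 2: monotonicity of $\sigma$.} We may assume that $\nabla w\otimes\nabla w\,dz$ converges to a positive semi-definite matrix of measures $M$. Testing the last relation in \eqref{4.7} with $\eta w$ gives
$\mathrm{tr}\,M=\sigma$, so that $e(w)dz\to\sigma/\mu$. We subtract the identities \eqref{3.2} for $v$ and $v'$ and use \eqref{4.7} and \eqref{4.8} to find
\begin{equation*}
 \partial_t\sigma\ge0,\qquad\dv(\sigma\,\mathrm{Id}-\mu M)=0\quad\hbox{on }Q' .
\end{equation*}
Hence $\sigma=\sigma_t\otimes dt$ with measures $\sigma_t\le\nu_0$ that are non-decreasing and right-continuous in $t$.

We test the second identity with $\zeta(t)\varphi(s)(x-x_0)$, where $s=|x-x_0|/r$, $\zeta\ge0$, and where $\varphi$ is a non-increasing cut-off function, constant near $0$. Since $M\ge0$, this gives
\begin{equation*}
 \int\zeta\big((n-\mu)\varphi(s)+s\varphi'(s)\big)\,d\sigma\le0 .
\end{equation*}
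Thus for all $t$ and $x_0$,
\begin{equation}\label{4.9}
 r\mapsto r^{\mu-n}\sigma_t(B_r(x_0))\quad\hbox{is non-decreasing for }r<1-|x_0| .
\end{equation}
Let $\theta_t(x_0)<\infty$ be its limit as $r\to0$.

If $x\in\supp\sigma_t$, then $(x,t)\in\supp\sigma$, so the $v_j$ are not uniformly bounded on any neighborhood of $(x,t)$. By Lemma \ref{lem3.1} ii) we then have
$\nu_0(\bar B_r(x))\ge\eps_0r^{n-\mu}$ for all small $r$. Since $d\sigma_t/d\nu_0>0$ almost everywhere with respect to $\sigma_t$, the differentiation theorem shows that
$\theta_t>0$ $\sigma_t$-almost everywhere.

If $\mu\notin\N$, Marstrand's theorem now gives $\sigma=0$ on $Q'$. As $\sigma\le\nu$ has no mass on $\{t=1/4\}$, it follows that $\sigma(\bar F)=0$. This contradicts \eqref{4.6} and proves i).

\emph{Step 3: the case $\mu\in\N$.} For $\eta\in C_c^\infty(B_1)$ the functions $t\mapsto\int(e(v)-e(v'))\eta\,dx$ are bounded in $W^{1,1}$ by \eqref{3.2}. Hence they converge in $L^1$ to
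$\mu^{-1}\int\eta\,d\sigma_t$. We pass to a subsequence such that at almost every time $t$ this convergence holds for a countable dense set of $\eta$, the relations \eqref{4.7} hold locally on the
slice $B_1\times\{t\}$, and $w(t)\to0$ in $L^2_{loc}$.

By Fatou's lemma, for almost every such $t$ there is a further subsequence along which $v(t)$, $v'(t)$ are bounded in $H^1\cap L^p(B_1)$ and $v_t(t)$, $v_t'(t)$ are bounded in $L^2(B_1)$.
Lemma \ref{lem4.3} then applies to $W_j=w(t)$, with
\begin{equation*}
 F_j=-w_t,\qquad E_j=S(v)-S(v')-S(w),\qquad G_j=v_t'\nabla v'-v_t\nabla v .
\end{equation*}
So for almost every $t$ we have $\theta_t\ge\theta_0$ $\sigma_t$-almost everywhere.

By \eqref{4.6} we have $\sigma(\bar F_\gamma)>0$, and so $\sigma_t(\bar B_{1/32})>0$ for $1/8<t<1/4$. For almost every such $t$ there is a point $x\in\bar B_{1/32}$ with $\theta_t(x)\ge\theta_0$, and \eqref{4.9} gives
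$\sigma_t(B_{1/4})\ge\sigma_t(B_{1/8}(x))\ge8^{\mu-n}\theta_0$. Thus $\sigma(F)\ge2\delta$, which contradicts \eqref{4.6}.
\end{proof}

\subsection{Steady scales are rare}
Let $\Sigma_1=\Sigma_0$ if $\mu\notin\N$, and let
\begin{equation*}
 \Sigma_1=\{z\in\Sigma_0;\ \kappa(z,r)\to0\hbox{ as }r\to0\}\quad\hbox{if }\mu\in\N .
\end{equation*}

\begin{proposition}\label{prop4.5}
For every $\varrho>0$ there is $\eps>0$ such that for all $z\in\Sigma_1$ there holds
\begin{equation*}
 \liminf_{N\to\infty}\frac1N\,\#\{1\le i\le N;\ \omega(z,\gamma^i)\le\eps\}\le\varrho .
\end{equation*}
\end{proposition}

\begin{proof}
Choose $L\ge1$ with $C_1L^{-\varrho}\le\gamma^{\alpha+1}$, and let $\eps\le\eps_1$ be as in Lemma \ref{lem4.2}. Suppose that the claim fails at $z\in\Sigma_1$. Fix $i_0$ such that $\gamma^{i_0}\le\eps$ and, if $\mu\in\N$,
such that $\kappa(z,\gamma^i)\le\eps$ for all $i\ge i_0$. Let $m_i=L^{-1}$ if $\omega(z,\gamma^i)\le\eps$, and $m_i=C_1$ otherwise. By the choice of $L$ there is $C_2$ with
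\begin{equation*}
 \Pi_N:=\prod_{i_0\le i<N}m_i\le C_2\gamma^{(\alpha+1)N}\quad\hbox{for all }N\ge i_0 .
\end{equation*}
None of these quantities depends on $k$. Since $u_k\to u$ in $L^p$, we can now fix $k$ such that $C_2a_k(z,\gamma^{i_0})\le\eps$ and $b_k(z,\gamma^{i_0})\le\delta$.

We claim that for all $N\ge i_0$ we have
\begin{equation}\label{4.10}
 a_k(z,\gamma^N)\le\Pi_N\,a_k(z,\gamma^{i_0})\le\eps\gamma^{(\alpha+1)N},
\end{equation}
and that in addition $b_k(z,\gamma^N)\le\delta$ if $\mu\in\N$. This is clear for $N=i_0$. Assume it for some $N$. If $\mu\in\N$, the bound for $b_k$ passes to $N+1$ by Lemma \ref{lem4.4} ii).
If $\omega(z,\gamma^N)>\eps$, then \eqref{4.10} passes to $N+1$ by \eqref{4.3}. If $\omega(z,\gamma^N)\le\eps$, then $b_k(z,\gamma^N)\le\delta$, either by hypothesis or by Lemma \ref{lem4.4} i), and
we use Lemma \ref{lem4.2} instead. This proves the claim.

The fixed function $u_k$ is bounded near $z$, so it violates the inequality in \eqref{3.8} for small $r$. Hence $u_l-u_k\not\equiv0$ on $P_r(z)$ for some $l>k$. By \eqref{4.2} we then have $u-u_k\ge u_l-u_k\ge c>0$ near $z$.
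Thus $a_k(z,\gamma^N)\ge c|F|\gamma^{\alpha N}$ for large $N$, which contradicts \eqref{4.10}.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}
For Theorem \ref{thm1} we take $\ell=\max\{d-1,0\}$. For $\beta>0$ and $0<R\le1$ let
\begin{equation*}
 \Sigma(\beta,R)=\{z\in\Sigma_0;\ \osc_{0<r\le R}\Theta(u;z,r)\le\beta\}.
\end{equation*}
At scales where $\omega$ is not small these sets are at most $d$-dimensional, in the following sense.

\begin{lemma}\label{lem5.1}
There is $C_0=C_0(n)$ such that for any $0<\gamma\le1/8$ and $\eps>0$ there is $\beta>0$ with the following property. Let $r\le\beta R$, let $A\subset\Sigma(\beta,R)$ have diameter at most $r$, and suppose that
$\omega(z,\gamma r)>\eps$ for all $z\in A$. Then $A$ is the union of at most $C_0\gamma^{-d}$ sets of diameter at most $\gamma r$.
\end{lemma}

\begin{proof}
If $V$ is an affine subspace of $\R^n$ and $I$ is an interval, a subset of $(V\cap\bar B_1)\times I$ with mutual distances at least $\gamma/2$ has at most
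\begin{equation}\label{5.1}
 C(n)\,\gamma^{-\dim V}(1+|I|\gamma^{-2})
\end{equation}
elements. Let $C_0=5C(n)$ and $N=\lfloor C_0\gamma^{-d}\rfloor+1$.

Suppose that there are counterexamples $A_j$, $r_j$, $R_j$ for $\beta=1/j$. Each $A_j$ contains points $z_j^1,\dots,z_j^N$ with mutual distances at least $\gamma r_j/2$. We choose $k_j$ so large that
the following three conditions hold at each $z_j^i$. Inequality \eqref{3.8} holds with $r=r_j$. The minimum in the definition of $\omega(z_j^i,\gamma r_j)$ exceeds $\eps$ for $k=k_j$. Finally,
$|\Theta(u_{k_j};z_j^i,r)-\Theta(u;z_j^i,r)|\le1/j$ for $r_j/j\le r\le jr_j$.

Consider the blow-up sequence $v_j=u_{k_j}^{z_j^1,r_j}$. We may assume that the rescaled points converge to $z^1,\dots,z^N\in\bar Q_1$. They all satisfy a) in Lemma \ref{lem3.2}, and so they are centers.
We relabel them so that $z^1$ has the largest time coordinate. By \eqref{3.8} we have $\nu(\overline{P_1(z^1)})\ge\eps_0$. Thus by Lemma \ref{lem3.3} all $x^i$ lie in $x^1+V$, where $\dim V\le d$.

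Since $N>C_0\gamma^{-d}$, the bound \eqref{5.1} shows that $\dim V\ge d-1$, and that $t^i<t^1-4\gamma^2$ for some $i$. In particular, $\dim V\ge\ell$. By Lemma \ref{lem3.3} ii) the functions $\partial_tv_j$, $\nabla_Vv_j$ and
$\alpha v_j+(x-x^i)\cdot\nabla v_j$ tend to $0$ in $L^2(Q_{2\gamma}(z^i))$. This contradicts the second condition on $k_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first dispose of $\Sigma_0\setminus\Sigma_1$, which is empty unless $d=n-\mu$. A subsequence of $|\partial_tu_k|^2dz$ converges to a finite measure $\lambda$ on $Q_3$, and
$\kappa(z,r)\le r^{\mu-n}\lambda(\overline{Q_r(z)})$. By Vitali's covering theorem, for each $c>0$ the set where $\limsup_{r\to0}\kappa(z,r)>c$ has finite $\cP^{n-\mu}$-measure. Hence
$\dim_\cP(\Sigma_0\setminus\Sigma_1)\le d$.

Now let $s>d$. After enlarging $C_0$, we may assume that every set of diameter at most $r$ is the union of at most $C_0\gamma^{-n-2}$ sets of diameter at most $\gamma r$. Choose $\varrho$ and $\gamma\le1/8$ with
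\begin{equation*}
 2\varrho(n+2)=\frac{s-d}2,\qquad2C_0\gamma^{(s-d)/2}\le\frac12 .
\end{equation*}
Let $\eps$ be given by Proposition \ref{prop4.5}, and then $\beta$ by Lemma \ref{lem5.1}. In view of \eqref{3.9} it suffices to show that $A=\Sigma_1\cap\Sigma(\beta,R)$ has $\cP^s(A)=0$ for each $R$.

Fix $i_0$ with $\gamma^{i_0}\le\beta R$. For $z\in A$ and $N>i_0$ let
\begin{equation*}
 X_N(z)=\{i_0<i\le N;\ \omega(z,\gamma^i)\le\eps\},\qquad A_N=\{z\in A;\ \#X_N(z)\le2\varrho N\}.
\end{equation*}
Given a set $X$ of at most $2\varrho N$ indices, we divide $\{z\in A;\,X_N(z)=X\}$ into at most $C(i_0,\gamma)$ pieces of diameter at most $\gamma^{i_0}$, and then subdivide repeatedly. In the step from
diameter $\gamma^{i-1}$ to $\gamma^i$ each piece yields at most $C_0\gamma^{-d}$ pieces if $i\notin X$, by Lemma \ref{lem5.1}, and at most $C_0\gamma^{-n-2}$ pieces if $i\in X$.
There are at most $2^N$ sets $X$. We thus cover $A_N$ by $M_N$ sets of diameter at most $\gamma^N$, where
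\begin{equation*}
 M_N\gamma^{sN}\le C\big(2C_0\gamma^{s-d-2\varrho(n+2)}\big)^N\le C2^{-N}.
\end{equation*}
By Proposition \ref{prop4.5} every point of $A$ lies in infinitely many of the sets $A_N$. Summing over $N\ge N_0$ and letting $N_0\to\infty$, we obtain $\cP^s(A)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Now we take $\ell=0$ and $\gamma=1/8$. Suppose that the set $\{t;\,(\xi(t),t)\in\Sigma_0\}$ has positive measure. By Egorov's theorem it has a subset $I$ of positive measure such that
\eqref{3.9} holds uniformly for the points $(\xi(t),t)$, $t\in I$. Let $t_0\in I$ be a point of density of $I$, and let $z_0=(\xi(t_0),t_0)$.

We claim that $\omega(z_0,r)\to0$ as $r\to0$. Otherwise $\omega(z_0,r_j)>c>0$ for some $r_j\to0$. Choose $t_j\in I$ with $(t_j-t_0)/r_j^2\to2$. Since $\xi\in C^{1/2}$, we may assume that
$(\xi(t_j)-\xi(t_0))/r_j\to x^1$. If $k_j$ is chosen as in the proof of Lemma \ref{lem5.1}, then both $(x^1,2)$ and $(0,0)$ are centers of $v_j=u_{k_j}^{z_0,r_j}$, while
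\begin{equation*}
 \int_{Q_1}\big(|\partial_tv_j|^2+|\alpha v_j+x\cdot\nabla v_j|^2\big)>c .
\end{equation*}
This contradicts Lemma \ref{lem3.3} ii) and proves the claim. Since $\kappa\le\omega$, we have $z_0\in\Sigma_1$. But then the claim contradicts Proposition \ref{prop4.5} with $\varrho=1/2$.
\end{proof}

\section{Minimal solutions and examples}
\subsection{Proof of Theorem \ref{thm3}}
We may assume that $u_0\not\equiv0$. Let $u^N$ be the global solution of the Dirichlet problem for $u_t-\Delta u=\min\{u,N\}^{p-1}$ with data $\min\{u_0,N\}$. The minimal solution is the increasing limit
$u=\lim_Nu^N$. It is the least nonnegative solution of
\begin{equation}\label{6.1}
 u(t)=e^{t\Delta}u_0+\int_0^te^{(t-s)\Delta}u^{p-1}(s)\,ds,
\end{equation}
where $e^{t\Delta}$ is the Dirichlet heat semigroup; see \cite{BC} or \cite{BS3}, Section 4.1. It agrees with the classical solution on the maximal interval of existence $]0,T[$ of the latter.
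The time $T_c$ is the supremum of all $t$ such that $u<\infty$ almost everywhere on $\Omega\times]0,t[$.

i) We use the concave truncation of Brezis-Cazenave-Martel-Ramiandrisoa \cite{BCMR}. The functions $\Phi_k(s)=s(1+s^{p-2}/k)^{-1/(p-2)}$ are bounded and concave, they increase to $s$ as $k\to\infty$, and they satisfy
$\Phi_k'(s)s^{p-1}=\Phi_k(s)^{p-1}$. We have
\begin{equation*}
 (\partial_t-\Delta)\Phi_k(u^N)\ge\Phi_k'(u^N)\min\{u^N,N\}^{p-1}.
\end{equation*}
By Duhamel's formula and Fatou's lemma, $\Phi_k(u)$ is a bounded supersolution of \eqref{6.1} on $]0,T_c[$ for the data $\Phi_k(u_0)$. Monotone iteration yields a bounded, hence classical, solution
$u_k\le\Phi_k(u)\le u$ on $]0,T_c[$ with these data. The $u_k$ increase to a solution of \eqref{6.1}, which equals $u$ by minimality.

Let $0<\tau<T$ and $\tau<T'<T_c$. Then $u_k(\tau)\to u(\tau)$ in $C^1(\bar\Omega)$. As the energy decreases, we have $\int_\Omega e(u_k(t))dx\le C$ for $t\ge\tau$. Hence $y=\int_\Omega u_k^2dx$ satisfies
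\begin{equation*}
 \frac12y'\ge\frac2\mu\int_\Omega u_k^p\,dx-C\ge cy^{p/2}-C\quad\hbox{on }[\tau,T_c[ .
\end{equation*}
Since $y$ does not blow up before $T_c$, it is bounded on $[\tau,T']$ independently of $k$. Integrating, we find that $u\in L^p(\Omega\times]\tau,T'[)$. Thus Theorems \ref{thm1} and \ref{thm2} apply.
The projection $(x,t)\mapsto t$ maps a set of parabolic diameter $r$ to a set of diameter at most $r^2$, so $\mathcal T$ has dimension at most $d/2$.

ii) It suffices to bound $u$ near $\partial\Omega\times[\tau,T']$, which we do by the reflection argument of \cite{NST}. For a unit vector $\mathbf e$ let $h(\mathbf e)=\max_{\bar\Omega}x\cdot\mathbf e$. The maximum is attained only at boundary
points with outer normal $\mathbf e$. By Hopf's lemma and compactness there is $s_0>0$ such that for all $\mathbf e$ and all large $k$ we have $\mathbf e\cdot\nabla u_k(x,\tau)<0$ whenever
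$x\in\bar\Omega$ and $x\cdot\mathbf e\ge h(\mathbf e)-2s_0$. At boundary points of this region $-\mathbf e$ therefore points into $\Omega$.

For $s\le s_0$ the reflection of the cap $\{x\in\Omega;\,x\cdot\mathbf e>h(\mathbf e)-s\}$ in its base thus lies in $\Omega$, and $u_k(\tau)$ is not larger at a point of the cap than at its mirror image. By the maximum principle this persists for $t>\tau$.
Hence $\mathbf e\cdot\nabla u_k\le0$ where $x\cdot\mathbf e>h(\mathbf e)-s_0$ and $t\ge\tau$.

As $\Omega$ is convex, every $x_0\in\partial\Omega$ realizes $h(\mathbf e_0)$ for its outer normal $\mathbf e_0$. Using all $\mathbf e$ close to $\mathbf e_0$, we see that each $x$ near $\partial\Omega$ is the vertex of a cone in $\Omega$
of fixed volume on which $u_k(\cdot,t)\ge u_k(x,t)$. The bound for $y$ now gives a uniform bound for $u_k$ near $\partial\Omega\times[\tau,T']$. \qed

\subsection{Optimality}\label{opt}
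Let $m=\lfloor\mu\rfloor+1$, so that $3\le m\le n$ and $p>2m/(m-2)$. On the unit ball $B^m\subset\R^m$ consider a borderline solution, that is, the increasing limit of the global, decaying classical solutions
with data $\theta\varphi$, where $0\le\varphi\in C_c^\infty(B^m)$ is non-zero and $\theta$ increases to its threshold value. By \cite{CDZ} this solution blows up in finite time. As in Section 6.1 it belongs to $L^p_{loc}$ and
is locally bounded near the boundary, so it has an interior singular point.

Extending all these functions constantly to $B^m\times\R^{n-m}$, we obtain an increasing limit as in Theorem \ref{thm1} with $\dim_\cP\Sigma\ge n-m$. If $\mu\notin\N$, then $n-m=d$, and
Theorem \ref{thm1} is optimal. If $\mu\in\N$, then $n-m=d-1$.

For $p\ge p_{JL}$ the positive radial steady states on $\R^n$ are ordered, and they increase to
$u_*=(\alpha(n-2-\alpha))^{1/(p-2)}|x|^{-\alpha}\in L^p_{loc}$; see \cite{QS}, Section 9. Here $\Sigma=\{0\}\times\R$, so the restriction on $p$ in Theorem \ref{thm2} is necessary.

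\subsection{Open problems}
Our results bound the dimension of the singular set, but they do not show that singular times are isolated, as they are for radial solutions. Is $\Sigma$ discrete when $d=0$?
Does $\mathcal T$ have measure zero also when $d\ge2$? For $\mu\in\N$, is the optimal bound $d$ or $d-1$? Does the estimate $\dim_\cP\Sigma\le d$ extend to boundary singularities on non-convex domains?
Finally, we have not addressed the question raised in \cite{BS3} whether complete blow-up can occur while the energy stays bounded.

\end{document}
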